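\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title[Volumes of complete K\"ahler manifolds]{Ricci curvature, volumes and a J\o rgensen-Thurston theorem for complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the finite volumes of complete K\"ahler-Einstein $n$-manifolds with $Ric(\omega)=-\omega$ form a well-ordered set. In particular, they are bounded below by a positive constant depending only on $n$. Nothing is assumed about the sectional curvature or the topology. For $n\ge2$ the order type of this set is at least that of the volumes of hyperbolic $3$-manifolds. More generally, on a complete K\"ahler manifold of finite volume whose Ricci curvature is bounded, nonpositive and somewhere negative, $\int_M(-Ric(\omega))^n$ lies in a well-ordered set depending only on $n$. This gives a universal lower bound for the $L^n$ norm of the scalar curvature and a Hurwitz bound for the group of holomorphic isometries. The proof combines a sharp B\'ezout inequality for integrable pluricanonical forms, estimates of the Bergman kernel, Dickson's lemma and a theorem of Hacon, McKernan and Xu.
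\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a dimension and a class of complete Riemannian manifolds with a normalization of the curvature. The finite volumes which occur form the \emph{volume spectrum} of the class. There are three classical questions about it.
\begin{enumerate}
\item Is the spectrum bounded away from zero?
\item Is it discrete? If not, is it at least well-ordered, that is, free of infinite strictly decreasing sequences?
\item Is the number of symmetries of a manifold at most linear in its volume?
\end{enumerate}

For hyperbolic surfaces the answers come from the Gauss-Bonnet formula and Hurwitz's theorem. For locally symmetric spaces of noncompact type, (1) and (3) were settled by Kazhdan and Margulis \cite{KazhdanMargulis}. Wang \cite{Wang} proved discreteness for hyperbolic manifolds of dimension at least four. In dimension three the spectrum is no longer discrete, and the theorem of J\o rgensen and Thurston says that it is well-ordered of type $\boldsymbol\omega^{\boldsymbol\omega}$, where $\boldsymbol\omega$ is the first infinite ordinal (see \cite{Gromov}).

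Far less is known for Einstein metrics with negative Einstein constant. The Einstein equation gives no bound on the sectional curvature, so the usual description of the thin part is not available. In real dimension four, Cheeger and Tian \cite{CheegerTian} bounded the volume from below in terms of the $L^2$ norm of the curvature. Anderson \cite{Anderson} extended Dehn filling to Einstein metrics in higher dimensions. To our knowledge, (1) and (2) are open for complete Einstein manifolds in general.

In this paper we answer all three questions for K\"ahler-Einstein metrics, the symmetries being the holomorphic ones. All manifolds are connected, and $n$ is the complex dimension. For a K\"ahler form $\omega$ we put $dV=\omega^n/n!$ and $S=\mathrm{tr}_\omega Ric(\omega)$, which is half of the Riemannian scalar curvature. Let
$$
\mathcal S_n:=\left\{\vol(M,\omega)<\infty:\ (M,\omega)\ \text{complete K\"ahler},\ \dim M=n,\ Ric(\omega)=-\omega\right\}.
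$$
The volume of a compact member is an integral multiple of $(2\pi)^n/n!$, so the difficulty lies with the noncompact ones.

\begin{theorem}\label{th:KE}
The set $\mathcal S_n$ is well-ordered. In particular, there exists $\varepsilon_n>0$ such that every complete K\"ahler $n$-manifold with $Ric(\omega)=-\omega$ has volume at least $\varepsilon_n$.
\end{theorem}

As for hyperbolic $3$-manifolds, well-ordering cannot be improved to discreteness.

\begin{proposition}\label{prop:accumulate}
Let $n\ge2$. For all positive integers $r,q_1,\dots,q_r$,
$$
\frac{(2\pi)^n}{2}\Big(4(r+1)-\frac1{q_1}-\cdots-\frac1{q_r}\Big)\in\mathcal S_n .
$$
Hence the order type of $\mathcal S_n$ is at least $\boldsymbol\omega^{\boldsymbol\omega}$.
\end{proposition}

Theorem \ref{th:KE} is a special case of a statement in which the Einstein equation plays no role. Write
$$
\theta:=-\frac1{2\pi}Ric(\omega).
$$

\begin{theorem}\label{th:Main}
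For each $n$ there is a well-ordered set $\mathcal W_n\subset(0,\infty)$ with the following property. Let $(M,\omega)$ be a complete K\"ahler $n$-manifold such that
\begin{equation}\label{eq:hyp}
\vol(M,\omega)<\infty,\qquad \inf_M S>-\infty,\qquad Ric(\omega)\le0,\qquad Ric(\omega)<0\ \text{at some point}.
\end{equation}
Then for every finite group $G$ of holomorphic isometries of $M$,
$$
\frac1{|G|}\int_M\theta^n\in\mathcal W_n .
$$
\end{theorem}

If $Ric(\omega)=-\omega$, then $\vol(M,\omega)=\frac{(2\pi)^n}{n!}\int_M\theta^n$. So Theorem \ref{th:KE} follows by taking $G$ trivial.

\begin{remark}
Finiteness of the volume cannot be dropped from Theorem \ref{th:Main}. For any $a>0$, the metric $(1+|z|^2)^a\,i\,dz\wedge d\bar z$ on $\mathbb C$ satisfies the other hypotheses and has $\int_{\mathbb C}\theta=a$.
\end{remark}

Put $w_n:=\min\mathcal W_n$. For compact Hermitian manifolds, Chen, Xiong and Zhang \cite{CXZ} bounded the $L^n$ norm of the scalar curvature from below by the canonical volume, and deduced a universal lower bound on projective manifolds of general type. Their use of the arithmetic-geometric mean inequality applies here as well.

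\begin{corollary}\label{cor:Hurwitz}
Let $(M,\omega)$ be a complete K\"ahler $n$-manifold satisfying \eqref{eq:hyp}. Then the group $\mathcal G$ of all holomorphic isometries of $M$ is finite, and
$$
\int_M|S|^n\,dV\ge\frac{(2\pi n)^n}{n!}\,w_n\,|\mathcal G|.
$$
In particular, if $S\ge-n$, then $\vol(M,\omega)\ge\frac{(2\pi)^n}{n!}\,w_n\,|\mathcal G|$.
\end{corollary}

\begin{proof}
The Lie group $\mathcal G$ acts properly. It is compact, since otherwise a small ball would have infinitely many disjoint translates. By Theorem \ref{th:Main}, each of its finite subgroups has order at most $w_n^{-1}\int_M\theta^n$. Hence $\mathcal G$ contains no circle, so it is finite and obeys the same bound. The eigenvalues of $-Ric(\omega)$ are nonnegative with sum $|S|$, so $(2\pi\theta)^n\le(|S|/n)^n\,n!\,dV$.
\end{proof}

Our set $\mathcal W_1$ has least element $1/42$, so for curves this is Hurwitz's bound. Theorem \ref{th:KE} also yields a gap for metrics subject only to a bound on the scalar curvature.

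\begin{corollary}\label{cor:MinVol}
Suppose that $M$ carries a complete K\"ahler metric $\omega_0$ with $Ric(\omega_0)=-\omega_0$, of finite or infinite volume. Then
$$
\inf\left\{\vol(M,\omega):\ \omega\ \text{complete K\"ahler},\ S(\omega)\ge-n\right\}\in\mathcal S_n\cup\{\infty\}.
$$
In particular, this infimum is at least $\varepsilon_n$.
\end{corollary}

By Cheng-Yau \cite{ChengYau} and Mok-Yau \cite{MokYau}, this applies to every manifold whose universal cover is a bounded pseudoconvex domain.

The closest earlier results are compactification theorems. Siu and Yau \cite{SiuYau} compactified complete K\"ahler manifolds of finite volume and pinched negative sectional curvature. Nadel and Tsuji \cite{NadelTsuji} treated negative Ricci curvature under a pseudoconcavity hypothesis. Mok and Zhong \cite{MokZhong} proved quasi-projectivity assuming finite volume, negative Ricci curvature, bounded sectional curvature and finite topological type. On the algebraic side, the volumes of log canonical pairs with standard coefficients form a well-ordered set, by Alexeev \cite{Alexeev} for surfaces and by Hacon, McKernan and Xu \cite{HMX14} in general.

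We have neither a curvature bound nor any topological finiteness, and we do not compactify $M$. Instead we compare $\int_M\theta^n$ with the volumes of a family of log canonical pairs. The first tool is a B\'ezout inequality of the kind introduced by Demailly \cite{Demailly85} and Mok-Zhong \cite{MokZhong}. With an exponential weight it holds with the sharp constant and needs no pointwise gradient estimate. Together with Siegel's classical counting argument, it gives a meromorphic map $F$ from $M$ to a projective manifold $X$ which covers almost every point the same finite number of times. A logarithmic form on $X$ is holomorphic on $M$ when it satisfies one condition for each of possibly infinitely many hypersurfaces of $M$. We show that these conditions are monomial, so that Dickson's lemma reduces them to finitely many. A related reduction to finitely many monomial valuations occurs in \cite{HMX13}. Finally, the Bergman kernel shows that the resulting pairs account for all of $\int_M\theta^n$.

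The method is confined to K\"ahler metrics, and it gives no explicit value for $\varepsilon_n$. It also leaves the following open.

\begin{question}
What are the order type and the least element of $\mathcal S_n$ for $n\ge2$?
\end{question}

\section{Preliminaries}

\subsection{Integrable pluricanonical forms}
We normalize $d^c$ so that $dd^c=\frac i{2\pi}\partial\bar\partial$. If $\omega=i\sum g_{j\bar k}dz_j\wedge d\bar z_k$, then $\theta=dd^c\log\det(g_{j\bar k})$. Under \eqref{eq:hyp} we have
\begin{equation}\label{eq:theta}
0\le\theta\le C\omega,\qquad 0<\int_M\theta^n<\infty .
\end{equation}
By completeness there are $\chi_\nu\in C_0^\infty(M)$ with $0\le\chi_\nu\le1$ and $\sup|d\chi_\nu|\to0$, such that $\chi_\nu=1$ on any given compact set for large $\nu$.

A section $s=f\,(dz_1\wedge\cdots\wedge dz_n)^{\otimes m}$ of $mK_M$ has pointwise norm $|s|^2=|f|^2\det(g_{j\bar k})^{-m}$. The measure $|s|^{2/m}dV$ does not depend on the metric. We call a meromorphic $m$-canonical form \emph{integrable} if this measure is finite. Following Sakai \cite{Sakai}, put
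$$
R_m:=\left\{s\in H^0(M,mK_M):\ \int_M|s|^{2/m}dV<\infty\right\}.
$$
This is a vector space, and $R_m\cdot R_l\subset R_{m+l}$ by H\"older's inequality. On a compact manifold, a meromorphic $m$-canonical form whose poles lie on a simple normal crossing divisor is integrable exactly when all its poles have order less than $m$.

Let $\mathbf s=(s_0,\dots,s_N)$ be a finite family of holomorphic sections of a line bundle, not all zero. We denote by $T_{\mathbf s}$ the pull-back of the Fubini-Study form by $[s_0:\cdots:s_N]$, and we always integrate its powers over the complement of the common zeros. For sections of $mK_M$,
$$
T_{\mathbf s}=m\theta+dd^c\log\sum|s_j|^2 .
$$

\subsection{Volumes of log canonical pairs}
Let $X$ be a projective $n$-manifold. The volume of a line bundle $L$ is $\vol(L)=\limsup n!\,h^0(lL)/l^n$. It extends to a continuous function of $\mathbb Q$-divisors, which is homogeneous of degree $n$ and does not decrease when an effective divisor is added \cite[\S\,2.2.C]{Lazarsfeld}. For a family $\mathbf s$ of sections of $L$, the integral $\int_XT_{\mathbf s}^n$ is the self-intersection of the moving part on a resolution of the base locus. Hence
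\begin{equation}\label{eq:moving}
\int_XT_{\mathbf s}^n\le\vol(L).
\end{equation}
If $L$ is big and $\mathbf s_l$ is a basis of $H^0(X,lL)$, then Fujita approximation gives
\begin{equation}\label{eq:Fujita}
\limsup_{l\to\infty}\,l^{-n}\int_XT_{\mathbf s_l}^n=\vol(L)
\end{equation}
(see \cite[Theorem 11.4.11]{Lazarsfeld}).

Let $\mathcal V_n$ be the set of positive numbers $\vol(K_X+D)$, where $X$ is a projective $n$-manifold and $D$ has simple normal crossing support and coefficients in $\{1-1/e:e=1,2,\dots\}\cup\{1\}$.

\begin{theorem}[cf. \cite{HMX14}, Theorem 1.3]\label{th:HMX}
The set $\mathcal V_n$ is well-ordered.
\end{theorem}

The closure $\overline{\mathcal V}_n$ in $\mathbb R$ is then well-ordered too, and it has the same positive minimum. We define
$$
\mathcal W_n:=\left\{kv:\ k=1,2,\dots,\ v\in\overline{\mathcal V}_n\right\}.
$$
In a decreasing sequence $k_iv_i$ the integers $k_i$ are bounded, hence constant along a subsequence. Thus $\mathcal W_n$ is well-ordered.

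\subsection{Monomial valuations}\label{subsec:monomial}
Let $\Delta=\sum\Delta_i$ be a reduced simple normal crossing divisor on $X$. Let $Y$ be a stratum, say a component of $\Delta_1\cap\cdots\cap\Delta_r$, and let $a\in\mathbb Z_{>0}^r$. Near a point of $Y$ take coordinates $y=(y',y'')$ with $y'=(y_1,\dots,y_r)$ and $\Delta_i=\{y_i=0\}$. For a nonzero section of a line bundle, written locally as $f=\sum_bc_b(y'')\,y'^{\,b}$, put
$$
v_{Y,a}(f):=\min\{a\cdot b:\ c_b\not\equiv0\}.
$$
This is the monomial valuation with weights $a$ at the generic point of $Y$, and it is independent of the choices. We need two standard facts.
\begin{enumerate}
\item If $a\le a'$ componentwise, then $v_{Y,a}(f)\le v_{Y,a'}(f)$.
\item Given finitely many pairs $(Y_j,a^j)$, there is a composition $\pi:X'\to X$ of blow-ups of strata with the following properties. The reduced preimage $\Delta'$ of $\Delta$ has simple normal crossings, $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$, and $v_{Y_j,a^j}=e_j\,\ord_{P_j}$. Here $P_j$ is a component of $\Delta'$ and $e_j$ is the greatest common divisor of the entries of $a^j$.
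\end{enumerate}
For (2), blow up the centers of the valuations repeatedly. Each center is a stratum, and the process terminates by \cite[Lemma 2.45]{KollarMori}.

We also use Dickson's lemma: a subset of $\mathbb Z_{>0}^r$ has only finitely many minimal elements for the componentwise order.

\subsection{The $L^2$ estimate for $\bar\partial$}

\begin{theorem}[cf. \cite{Demailly82}, Th\'eor\`eme 4.1]\label{th:L2}
Let $(M,\omega)$ be a complete K\"ahler manifold and $L$ a Hermitian holomorphic line bundle with curvature form $\Theta\ge0$. Let $\alpha$ be a smooth, compactly supported, $\bar\partial$-closed $L$-valued $(n,1)$-form, and suppose that $\Theta\ge\omega$ on its support. Then there is an $L$-valued $(n,0)$-form $u$ with $\bar\partial u=\alpha$ and $\int_M|u|^2dV\le\int_M|\alpha|^2dV$.
\end{theorem}

From now until the end of \S\,\ref{sec:main}, $(M,\omega)$ and $G$ are as in Theorem \ref{th:Main}.

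\section{Upper bounds for pluricanonical systems}

\begin{lemma}\label{lm:mass}
Let $v\ge0$ be a smooth function on $M$ with $\theta_v:=\theta+dd^cv\ge0$ and $\int_Me^vdV<\infty$. Then
$$
\int_M\theta_v^k\wedge\omega^{n-k}\le\int_M\theta^k\wedge\omega^{n-k},\qquad 1\le k\le n.
$$
\end{lemma}

\begin{proof}
Fix $0<a\le1$. Let $Q$ be a smooth closed positive $(n-1,n-1)$-form with $\int_Me^{av}\omega\wedge Q<\infty$. By Stokes' theorem and the Cauchy-Schwarz inequality,
\begin{eqnarray*}
\int_M\chi_\nu^2e^{av}dd^cv\wedge Q
&=&-a\int_M\chi_\nu^2e^{av}dv\wedge d^cv\wedge Q-2\int_M\chi_\nu e^{av}d\chi_\nu\wedge d^cv\wedge Q\\
&\le&\frac1a\int_Me^{av}d\chi_\nu\wedge d^c\chi_\nu\wedge Q .
\end{eqnarray*}
The last integral is at most $C\sup|d\chi_\nu|^2\int_Me^{av}\omega\wedge Q$, which tends to zero. Fatou's lemma gives
\begin{equation}\label{eq:step}
\int_Me^{av}\theta_v\wedge Q\le\int_Me^{av}\theta\wedge Q.
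\end{equation}

For $j+k\le n$ set
$$
I(j,k):=\int_Me^{av}\theta_v^j\wedge\theta^k\wedge\omega^{n-j-k}.
$$
By \eqref{eq:theta}, $I(0,k)$ is finite for all $k$. Suppose that $I(j,k)$ is finite for some $j$ and all $k$. Then \eqref{eq:step} applies to $Q=\theta_v^j\wedge\theta^k\wedge\omega^{n-1-j-k}$ and yields $I(j+1,k)\le I(j,k+1)<\infty$. By induction $I(k,0)\le I(0,k)$. Since $v\ge0$, we obtain
$$
\int_M\theta_v^k\wedge\omega^{n-k}\le\int_Me^{av}\theta^k\wedge\omega^{n-k}.
$$
Now let $a\to0$ and use dominated convergence.
\end{proof}

\begin{proposition}\label{prop:Bezout}
For every finite family $\mathbf s$ in $R_m$, not all zero,
\begin{equation}\label{eq:Bezout}
\int_MT_{\mathbf s}^k\wedge\omega^{n-k}\le m^k\int_M\theta^k\wedge\omega^{n-k},\qquad1\le k\le n.
\end{equation}
Moreover, there is a constant $C_1$ such that
\begin{equation}\label{eq:Siegel}
\dim R_m\le C_1m^n,\qquad m\ge1 .
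\end{equation}
\end{proposition}

\begin{proof}
For $\varepsilon>0$ put
$$
v_\varepsilon:=\frac1m\log\Big(1+\varepsilon^{-1}\sum|s_j|^2\Big).
$$
Then $v_\varepsilon\ge0$, and $e^{v_\varepsilon}$ is integrable since the volume is finite and $s_j\in R_m$. If $f_j$ is the local coefficient of $s_j$, then
$$
m\theta_{v_\varepsilon}=dd^c\log\Big(\varepsilon\det(g_{j\bar k})^m+\sum|f_j|^2\Big)\ge0,
$$
because $\log\det(g_{j\bar k})$ is plurisubharmonic. As $\varepsilon\to0$, these forms converge to $T_{\mathbf s}$ outside the common zeros. So \eqref{eq:Bezout} follows from Lemma \ref{lm:mass} and Fatou's lemma.

If the family consists of one section $s\ne0$, the same forms converge weakly to the current of integration $[\mathrm{div}\,s]$. Hence
$$
\int_M[\mathrm{div}\,s]\wedge\omega^{n-1}\le m\int_M\theta\wedge\omega^{n-1}.
$$
Fix $x_0\in M$. By Lelong's inequality in a coordinate ball around $x_0$, the vanishing order of $s$ at $x_0$ is at most $Cm$, with $C$ independent of $m$ and $s$. Thus $R_m$ injects into the space of jets of order $\lfloor Cm\rfloor$ at $x_0$, which proves \eqref{eq:Siegel}.
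\end{proof}

\section{The Bergman kernel and invariant sections}

Let $H_m$ be the space of $s\in H^0(M,mK_M)$ with $\int_M|s|^2dV<\infty$. Since the volume is finite, $H_m\subset R_m$, so $H_m$ has finite dimension. For an orthonormal basis $\{\sigma_j\}$, the Bergman kernel function is
$$
B_m(x):=\sum|\sigma_j(x)|^2=\sup\left\{|s(x)|^2:\ s\in H_m,\ \|s\|\le1\right\}.
$$
It is $G$-invariant. Let $M_+$ be the open set where $\theta>0$. The following is a weak form of Tian's peak section estimate \cite{Tian}.

\begin{lemma}\label{lm:Bergman}
$\frac1m\log B_m\to0$ locally uniformly on $M_+$.
\end{lemma}

\begin{proof}
Fix $x_0\in M_+$ and $\delta>0$. Take a coordinate ball $U\Subset M_+$ centered at $x_0$, of diameter less than one, on which $K_M$ has a holomorphic frame $\epsilon$ with $e^{-\delta}\le|\epsilon|^2\le e^{\delta}$. Let $x\in\frac14U$. Below, $C$ is independent of $m$ and $x$. The mean value inequality gives $B_m(x)\le Ce^{2\delta m}$.

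Choose $\rho\in C_0^\infty(U)$ with $0\le\rho\le1$ and $\rho=1$ on $\frac12U$. For $0\le t\le1$ put
$$
\psi_t:=n\rho\log\left(|z-x|^2+t\right).
$$
For $t>0$ we have $i\partial\bar\partial\psi_t\ge-C\omega$, uniformly in $t$ and $x$. So for large $m$ the form $2\pi(m-1)\theta+i\partial\bar\partial\psi_t$ is nonnegative on $M$ and at least $\omega$ on $U$. Apply Theorem \ref{th:L2} to $L=(m-1)K_M$, with its metric multiplied by $e^{-\psi_t}$, and to $\alpha=\bar\partial\rho\otimes\epsilon^{m}$. Taking a weak limit as $t\to0$, we obtain $u$ with $\bar\partial u=\alpha$ and
$$
\int_M|u|^2e^{-\psi_0}dV\le Ce^{\delta m}.
$$
Near $x$ the section $u$ is holomorphic and $e^{-\psi_0}$ is not integrable, so $u(x)=0$. As $\psi_0\le0$, the holomorphic section $s=\rho\epsilon^m-u$ satisfies $\|s\|^2\le Ce^{\delta m}$ and $|s(x)|^2\ge e^{-\delta m}$. Hence $B_m(x)\ge C^{-1}e^{-2\delta m}$. Since $x_0$ and $\delta$ are arbitrary, the lemma follows.
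\end{proof}

Let $R_m^G\subset R_m$ be the subspace of $G$-invariant forms.

\begin{proposition}\label{prop:lower}
For every $\varepsilon>0$ there exist $m$ and a finite family $\mathbf s$ in $R_m^G$ such that
$$
m^{-n}\int_MT_{\mathbf s}^n\ge\int_M\theta^n-\varepsilon .
$$
\end{proposition}

\begin{proof}
Put $N=|G|$. Let $\{\sigma_j\}$ be an orthonormal basis of $H_l$, and write $\sigma(\xi)=\sum\xi_j\sigma_j$. Expand
$$
\prod_{g\in G}g^*\sigma(\xi)=\sum_{|\beta|=N}\frac{\xi^\beta}{\sqrt{\beta!}}\,s_\beta .
$$
The coefficients $s_\beta$ lie in $R^G_{lN}$, and we call this family $\mathbf s_l$. Let the $\xi_j$ be independent standard complex Gaussian variables. Then
$$
\Phi_l(x):=\sum_\beta|s_\beta(x)|^2=\mathbb E\prod_{g\in G}|\sigma(\xi)(gx)|^2 .
$$
Each factor has the distribution of $B_l(x)|\xi_1|^2$. The inequalities of Jensen and H\"older give
$$
e^{N\,\mathbb E\log|\xi_1|^2}B_l^N\le\Phi_l\le N!\,B_l^N .
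$$
By Lemma \ref{lm:Bergman}, $(lN)^{-1}\log\Phi_l\to0$ locally uniformly on $M_+$. The Monge-Amp\`ere operator is continuous under locally uniform convergence of plurisubharmonic functions \cite{BedfordTaylor}. Therefore $(lN)^{-n}T_{\mathbf s_l}^n\to\theta^n$ weakly on $M_+$, and
$$
\liminf_{l\to\infty}\,(lN)^{-n}\int_MT_{\mathbf s_l}^n\ge\int_{M_+}\theta^n=\int_M\theta^n. \qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{th:Main}}\label{sec:main}

The proof has four steps:
\begin{itemize}
\item[Step 1:] Construct a meromorphic map $F$ from $M$ to a projective manifold such that all forms in $R_m^G$ are pull-backs of rational forms;
\item[Step 2:] Show that $F$ has a degree, and that $|G|$ divides it;
\item[Step 3:] Describe by a boundary divisor the logarithmic forms which are holomorphic on $M$;
\item[Step 4:] Compare the volumes.
\end{itemize}

\medskip
\noindent\textbf{Step 1: A projective model.}
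Let $\mathcal F$ be the field of quotients $s/t$, where $s,t\in R^G_m$ for some $m$ and $t\ne0$. By \eqref{eq:theta} and Proposition \ref{prop:lower}, some family of invariant forms defines a map of generic rank $n$. Hence there are $s_0,\dots,s_n\in R_{m_0}^G$ such that the functions $z_j:=s_j/s_0$ satisfy
$$
dz:=dz_1\wedge\cdots\wedge dz_n\not\equiv0 .
$$
In particular, $z_1,\dots,z_n$ are algebraically independent.

\begin{lemma}\label{lm:field}
$\mathcal F$ is a finite extension of $\mathbb C(z_1,\dots,z_n)$. Every $s\in R_m^G$ has the form $f\,(dz)^{\otimes m}$ with $f\in\mathcal F$.
\end{lemma}

\begin{proof}
Fix an integer $q$ with $q+1>n!\,C_1m_0^n$. Let $t,t_0\in R_l^G$ with $t_0\ne0$. The products
$$
s_0^{\beta_0}\cdots s_n^{\beta_n}\,t^jt_0^{q-j},\qquad|\beta|=k,\quad0\le j\le q,
$$
lie in $R_{km_0+ql}$, and there are $(q+1)\binom{k+n}n$ of them. By \eqref{eq:Siegel} they are linearly dependent for large $k$. So $t/t_0$ is algebraic of degree at most $q$ over $\mathbb C(z_1,\dots,z_n)$. Since $q$ is fixed, the first assertion follows from the primitive element theorem.

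The Wronskian $W:=s_0^{n+1}dz$ is a holomorphic $G$-invariant section of $pK_M$, where $p=(n+1)m_0+1$. With $\mathbf s=(s_0,\dots,s_n)$ and $\Sigma=\sum|s_j|^2$, we have
$$
|W|^2\,\Sigma^{-n-1}dV=c_nT_{\mathbf s}^n .
$$
By H\"older's inequality and \eqref{eq:Bezout},
$$
\int_M|W|^{2/p}dV\le\Big(c_n\int_MT_{\mathbf s}^n\Big)^{1/p}\Big(\int_M\Sigma^{1/m_0}dV\Big)^{1-1/p}<\infty .
$$
Thus $W\in R_p^G$. For $s\in R_m^G$ it follows that $s/(dz)^{\otimes m}=s\,s_0^{(n+1)m}/W^m$ is a quotient of two elements of $R^G_{pm}$.
\end{proof}

Let $X\subset\mathbb P^L$ be any projective manifold with function field $\mathcal F$. Bringing its coordinate functions to a common denominator, we obtain a $G$-invariant meromorphic map
$$
F=[t_0:\cdots:t_L]:M\dashrightarrow X,\qquad t_j\in R_l^G,
$$
of generic rank $n$. By Lemma \ref{lm:field}, every element of $R_m^G$ is the pull-back of a unique rational $m$-canonical form on $X$.

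\medskip
\noindent\textbf{Step 2: The degree of $F$.}
Let $M'$ be the complement of the common zeros of the $t_j$.

\begin{lemma}\label{lm:degree}
There is a positive integer $d$, divisible by $|G|$, such that almost every point of $X$ has exactly $d$ preimages in $M'$.
\end{lemma}

\begin{proof}
Let $\mu(y)$ be the number of preimages of $y$ in $M'$. Let $T$ be the pull-back to $M'$ of the Fubini-Study form $\omega_X$ of $X$. By the area formula and \eqref{eq:Bezout}, $\int_X\mu\,\omega_X^n=\int_{M'}T^n<\infty$. So $\mu$ is integrable.

Let $\beta$ be a smooth $(2n-1)$-form on $X$. The closure of the graph of $F|_{M'}$ is an analytic subset of $M\times X$, and $\chi_\nu\beta$ has compact support in $M\times X$. Stokes' theorem on this analytic set gives
$$
\int_{M'}\chi_\nu F^*d\beta=-\int_{M'}d\chi_\nu\wedge F^*\beta .
$$
Outside the critical set of $F$, the form $T$ is a K\"ahler metric and $F^*\beta$ is bounded with respect to it. By the Cauchy-Schwarz inequality,
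\begin{eqnarray*}
\Big|\int_{M'}d\chi_\nu\wedge F^*\beta\Big|
&\le&C\Big(\int_{M'}d\chi_\nu\wedge d^c\chi_\nu\wedge T^{n-1}\Big)^{1/2}\Big(\int_{M'}T^n\Big)^{1/2}\\
&\le&C\sup|d\chi_\nu|\,\Big(\int_{M'}\omega\wedge T^{n-1}\Big)^{1/2}\Big(\int_{M'}T^n\Big)^{1/2}.
\end{eqnarray*}
This tends to zero by \eqref{eq:Bezout}. Hence $\int_X\mu\,d\beta=0$ for all $\beta$, so $\mu$ equals a constant $d$ almost everywhere. We have $d\ge1$, since $F(M')$ contains an open set.

Finally, $G$ preserves the fibers of $F$ and acts freely outside a proper analytic subset. The image of that subset has measure zero. Thus $|G|$ divides $d$.
\end{proof}

The number $d$ is the same for all birational models of $X$. The area formula now has two consequences. First, a rational pluricanonical form $\eta$ on $X$ is integrable if and only if $F^*\eta$ is. Second, if $\boldsymbol\eta$ is a finite family of rational $m$-canonical forms whose pull-backs lie in $R_m$, then
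\begin{equation}\label{eq:degree}
\int_MT_{F^*\boldsymbol\eta}^n=d\int_XT_{\boldsymbol\eta}^n .
\end{equation}

\medskip
\noindent\textbf{Step 3: The boundary divisor.}
For a $\mathbb Q$-divisor $D$, we regard $H^0(X,l(K_X+D))$ as the space of rational $l$-canonical forms whose poles are bounded by $lD$.

\begin{proposition}\label{prop:boundary}
Let $\Delta$ be a reduced simple normal crossing divisor on $X$. There exist a modification $X'\to X$ as in \S\,\ref{subsec:monomial} and a divisor $D\le\Delta'$, with coefficients in $\{1-1/e:e\ge1\}\cup\{1\}$, such that for all $l\ge1$
$$
H^0(X',l(K_{X'}+D))=\left\{\eta\in H^0(X,l(K_X+\Delta)):\ F^*\eta\ \text{is holomorphic on}\ M\right\}.
$$
\end{proposition}

\begin{proof}
Let $0\ne\eta\in H^0(X,l(K_X+\Delta))$. The meromorphic form $F^*\eta$ is holomorphic if and only if it has no pole along any irreducible hypersurface $E\subset M$. The map $F$ is holomorphic outside a set of codimension two. So a pole can occur only if $F(E)\subset\Delta$.

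Fix such an $E$, and let $\Delta_1,\dots,\Delta_r$ be the components of $\Delta$ which contain $F(E)$. Let $Y$ be the component of their intersection which contains $F(E)$. Choose a smooth point $x\in E$ at which $F$ is holomorphic, such that $F(x)$ lies on no other component of $\Delta$ and $F^{-1}(\Delta)=E$ near $x$. Take coordinates $(t,w)$ at $x$ with $E=\{t=0\}$, and coordinates $y=(y',y'')$ at $F(x)$ as in \S\,\ref{subsec:monomial}. Then
$$
y_i\circ F=t^{a_i}u_i(t,w),\qquad1\le i\le r,
$$
where $a_i\ge1$ and $u_i$ has no zeros. The bundle $K_X+\Delta$ is generated near $F(x)$ by
$$
\kappa=\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_r}{y_r}\wedge dy'' .
$$
We have $F^*\kappa=J(t,w)\,\frac{dt}t\wedge dw$ with $J$ holomorphic. If $J(0,\cdot)\equiv0$, then $F^*\kappa$ is holomorphic near $x$, and $E$ imposes no condition on $\eta$. Otherwise we call $E$ \emph{essential}, of type $(Y,a)$.

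We claim that for essential $E$,
\begin{equation}\label{eq:order}
\ord_E(F^*\eta)=v_{Y,a}(\eta)-l,
\end{equation}
where on the right $\eta$ is viewed as a section of $l(K_X+\Delta)$. To see this, consider the leading part of $F$,
$$
F_0(\tau,w):=\left(\tau^{a_1}u_1(0,w),\dots,\tau^{a_r}u_r(0,w),\ y''\circ F(0,w)\right),\qquad\tau\in\mathbb C^*.
$$
Expand $F^*(dy_i/y_i)$ and $F^*dy''$ in the frame $dt/t,\,dw$. At $t=0$ the coefficients agree with those of the pull-backs by $F_0$ in the frame $d\tau/\tau,\,dw$. Hence
$$
F_0^*\kappa=J(0,w)\,\frac{d\tau}\tau\wedge dw\not\equiv0,
$$
and the image of $F_0$ contains an open set. Write $\eta=f\kappa^{\otimes l}$ and $v=v_{Y,a}(f)$. Let $f_{\rm in}=\sum_{a\cdot b=v}c_b(y'')y'^{\,b}$ be the initial form of $f$. Then
$$
f\circ F=t^v\,f_{\rm in}(F_0(1,w))+O(t^{v+1}),\qquad f_{\rm in}(F_0(\tau,w))=\tau^vf_{\rm in}(F_0(1,w)).
$$
Since $f_{\rm in}\not\equiv0$, it does not vanish identically on the image of $F_0$. So $\ord_E(f\circ F)=v$, which proves \eqref{eq:order}.

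Thus $F^*\eta$ is holomorphic if and only if $v_{Y,a}(\eta)\ge l$ for every type $(Y,a)$ of an essential hypersurface. There may be infinitely many types. However, $\Delta$ has finitely many strata, and for a fixed stratum $v_{Y,a}(\eta)$ is nondecreasing in $a$. So it suffices to impose the condition for the minimal vectors $a$ of each stratum. By Dickson's lemma, these form a finite list $(Y_j,a^j)$, which does not depend on $l$ or $\eta$.

Take $X'$, $P_j$ and $e_j$ as in \S\,\ref{subsec:monomial}. The divisor $P_j$ determines the stratum $Y_j$ and the ray through $a^j$. Proportional vectors are comparable, so the $P_j$ are distinct. The conditions now read $\ord_{P_j}(\eta)\ge l/e_j$, where $\eta$ is viewed as a section of $l(K_{X'}+\Delta')$. Hence
$$
D:=\Delta'-\sum_j\frac1{e_j}P_j
$$
has the required property.
\end{proof}

\medskip
\noindent\textbf{Step 4: Comparison of volumes.}
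Let $\mathcal P$ be the collection of pairs $(X',D)$ obtained from Proposition \ref{prop:boundary}, as $X$ runs through the smooth projective models of $\mathcal F$ and $\Delta$ through their reduced simple normal crossing divisors. We claim that
\begin{equation}\label{eq:formula}
\int_M\theta^n=d\,\sup_{(X',D)\in\mathcal P}\vol(K_{X'}+D).
\end{equation}

Let $(X',D)\in\mathcal P$, let $0<\delta<1$ be rational, and put $L_\delta=K_{X'}+(1-\delta)D$. Suppose that $L_\delta$ is big. For sufficiently divisible $l$, let $\boldsymbol\eta_l$ be a basis of $H^0(X',lL_\delta)$. These forms have poles of order less than $l$ along a simple normal crossing divisor, so they are integrable. Their pull-backs are integrable by Step 2 and holomorphic by Proposition \ref{prop:boundary}. Thus they lie in $R_l$, and \eqref{eq:degree} and \eqref{eq:Bezout} give
$$
d\int_{X'}T_{\boldsymbol\eta_l}^n\le l^n\int_M\theta^n .
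$$
By \eqref{eq:Fujita}, $d\,\vol(L_\delta)\le\int_M\theta^n$. This is also true if $L_\delta$ is not big. Letting $\delta\to0$, we obtain the inequality $\ge$ in \eqref{eq:formula}.

Conversely, given $\varepsilon>0$, take a family $\mathbf s$ in $R_m^G$ as in Proposition \ref{prop:lower}. By Step 1, $\mathbf s=F^*\boldsymbol\eta$ for a family $\boldsymbol\eta$ of rational forms, and these are integrable by Step 2. After blowing up $X$, we may assume that all their poles lie on a reduced simple normal crossing divisor $\Delta$. Integrability forces the poles to have order less than $m$, so $\boldsymbol\eta\subset H^0(X,m(K_X+\Delta))$. Let $(X',D)$ be the pair associated with $\Delta$. Since $F^*\boldsymbol\eta$ is holomorphic, $\boldsymbol\eta\subset H^0(X',\lfloor m(K_{X'}+D)\rfloor)$. By \eqref{eq:degree} and \eqref{eq:moving},
$$
\int_M\theta^n-\varepsilon\le m^{-n}\int_MT_{\mathbf s}^n=d\,m^{-n}\int_{X'}T_{\boldsymbol\eta}^n\le d\,\vol(K_{X'}+D).
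$$
This proves \eqref{eq:formula}.

By \eqref{eq:theta}, the supremum in \eqref{eq:formula} is positive and finite, so it belongs to $\overline{\mathcal V}_n$. Since $|G|$ divides $d$, we conclude that $|G|^{-1}\int_M\theta^n\in\mathcal W_n$. \qed

\section{Proof of Corollary \ref{cor:MinVol}}

The metric $\omega_0$ has scalar curvature $-n$. By Theorem \ref{th:KE}, it suffices to show that $\omega_0^n\le\omega^n$ for every complete K\"ahler metric $\omega$ of finite volume with $S(\omega)\ge-n$. This is a form of the Schwarz lemma for volume forms (compare Yau \cite{Yau} and Li-Yau \cite{LiYau}). We include the short proof, since no lower bound on the Ricci curvature is available.

Put $u=\log(\omega_0^n/\omega^n)$ and $\Box=\mathrm{tr}_\omega\,i\partial\bar\partial$. By the arithmetic-geometric mean inequality,
$$
\Box u=\mathrm{tr}_\omega\omega_0+S(\omega)\ge n\left(e^{u/n}-1\right).
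$$
The right-hand side is at least $u^2/(2n)$ where $u\ge0$. Let $u_+=\max\{u,0\}$, and let $\chi_\nu$ be cut-off functions for $\omega$ as in \S\,2.1. Multiply by $\chi_\nu^6u_+$, integrate by parts, and apply the inequalities of Cauchy-Schwarz and H\"older:
$$
\int_M\chi_\nu^6u_+^3\,dV\le C\int_M\chi_\nu^4u_+^2|d\chi_\nu|^2dV\le C\Big(\int_M\chi_\nu^6u_+^3\,dV\Big)^{2/3}\Big(\int_M|d\chi_\nu|^6dV\Big)^{1/3}.
$$
Since the volume is finite, $\int_M|d\chi_\nu|^6dV\to0$. Hence $u_+\equiv0$. \qed

\section{Accumulation points of the spectrum}

The examples below are obtained by filling in a cusp at nodes of the boundary. On the algebraic side this is a familiar source of accumulation points of volumes (see \cite{AlexeevLiu}). To see that the volumes are realized by complete metrics on manifolds, we use the following theorem of R. Kobayashi \cite{Kobayashi}. If $D$ is a reduced simple normal crossing divisor on a projective $n$-manifold $X$ and $K_X+D$ is ample, then $X\setminus D$ has a unique complete K\"ahler metric with $Ric(\omega)=-\omega$, and $\int\theta^n=(K_X+D)^n$.

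\begin{proof}[Proof of Proposition \ref{prop:accumulate}]
First let $n=2$. Choose distinct points $y_1,\dots,y_{r+2}\in\mathbb C$. Let $C\to\mathbb P^1$ be the Galois cover obtained by adjoining the roots $(y-y_i)^{1/q_i}$ for $1\le i\le r$, and let $\Gamma$ be its group. The cover has ramification index $q_i$ over $y_i$ for $i\le r$, and it is unramified outside $\{y_1,\dots,y_r,\infty\}$. Let $Z\subset C$ be the reduced preimage of $\{y_1,\dots,y_{r+2},\infty\}$. Then
$$
b:=\deg(K_C+Z)=(r+1)|\Gamma| .
$$

Let $\pi:X\to\mathbb P^1\times C$ be the blow-up at all points $(0,c)$ with $c$ lying over one of $y_1,\dots,y_r$. Their number is $N=|\Gamma|\sum1/q_i$, which is less than $b$. Let $E$ be the sum of the exceptional curves, and let $D$ be the strict transform of
$$
\left(\{0,1,-1,\infty\}\times C\right)\cup\left(\mathbb P^1\times Z\right).
$$
This is a simple normal crossing divisor. Write $A=\{0\}\times C$, let $\widetilde A$ be its strict transform, and let $B$ be the pull-back of $K_C+Z$ to $\mathbb P^1\times C$. Since the centers are nodes,
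$$
K_X+D=\pi^*(2A+B)-E=\widetilde A+\pi^*(A+B).
$$
This divisor has degree $b-N>0$ on $\widetilde A$ and degree $1$ on each exceptional curve. It has positive degree on every other curve, as $A+B$ is ample. Its self-intersection is $4b-N>0$. Hence it is ample by the Nakai-Moishezon criterion.

The group $\Gamma$ acts on $X\setminus D$, and by uniqueness it preserves the K\"ahler-Einstein metric. The action is clearly free outside $E$. The stabilizer of an exceptional curve over $y_i$ acts on it by $[x:w]\mapsto[x:\zeta w]$ with $\zeta^{q_i}=1$, and the two fixed points lie on $D$. So the action is free on $X\setminus D$. The quotient is a complete K\"ahler-Einstein surface with
$$
\int\theta^2=\frac{4b-N}{|\Gamma|}=4(r+1)-\sum_{i=1}^r\frac1{q_i},
$$
and its volume is $2\pi^2$ times this number. For $n>2$, take the product with $n-2$ copies of the thrice-punctured sphere, which has area $2\pi$.

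Finally, fix $r$ and consider only the tuples with $q_{i+1}\ge rq_i^2$ for all $i<r$. In the lexicographic order they form a set of type $\boldsymbol\omega^r$. If two such tuples first differ at $q_i<q_i'$, then
$$
\frac1{q_i}-\frac1{q_i'}>\frac1{q_i'^2}>\sum_{j>i}\frac1{q_j'} .
$$
So the volume is strictly increasing on this set. Thus the order type of $\mathcal S_n$ is at least $\boldsymbol\omega^r$ for every $r$.
\end{proof}

\end{document}
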